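\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\agw}{\alpha_{\mathrm{GW}}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\SDP}{\mathrm{SDP}}
\newcommand{\NEXP}{\mathsf{NEXP}}
\newcommand{\comp}{\mathsf{Completeness}}
\newcommand{\sound}{\mathsf{Soundness}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\sgn}{\operatorname{sign}}
\newcommand{\ip}[1]{\langle #1\rangle}

\title{Comparing a MAX 2-CSP with MAX CUT is NEXP-complete}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Assuming the Unique Games Conjecture, the best approximation ratio for a MAX CSP is the integrality ratio of its canonical SDP relaxation. Raghavendra and Steurer compute this ratio to within $\eps$ in time doubly exponential in $1/\eps$, and their rounding schemes use $\poly(1/\eps)$ Gaussian vectors. The optimal schemes for MAX CUT and MAX 2-SAT, and the conjecturally optimal ones for MAX DI-CUT and MAX 2-AND, use a single Gaussian vector. One may therefore hope that the general theory can be greatly simplified.

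We show that it cannot, already for constraints on two variables over one fixed domain. Given a family of such payoffs, and $1/\eps$ in unary, it is $\NEXP$-complete to decide whether its ratio equals the MAX CUT ratio $\agw\simeq0.87856$ or is at most $\agw-\eps$. Computing ratios thus requires time exponential in a power of $1/\eps$, unconditionally, and it requires doubly exponential time if $\NEXP$ does. We also show, unconditionally, that $(1/\eps)^{\Omega(1)}$ Gaussian vectors may be needed to round to within $\eps$ of the optimal ratio.
\end{abstract}

\section{Introduction}

Goemans and Williamson \cite{GW} approximated MAX CUT to within $\agw\simeq0.87856$ by rounding a semidefinite program (SDP) with a random hyperplane. Khot, Kindler, Mossel and O'Donnell \cite{KKMO} proved this optimal under Khot's Unique Games Conjecture (UGC). For MAX 2-SAT, the threshold rounding of Lewin, Livnat and Zwick \cite{LLZ} is optimal under UGC \cite{A07,BHZ}. Raghavendra \cite{R08} then showed that, under UGC, the best ratio for every constraint satisfaction problem (CSP) is the integrality ratio of one canonical SDP. A proof of UGC was recently announced \cite{OAI}. Our results concern the integrality ratio and do not depend on it.

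Raghavendra's theorem does not say what the ratio is. Raghavendra and Steurer \cite{RS} showed that for 2-CSPs over a domain of size $q$ it can be computed to within $\eps$ in time $\exp(\exp(\poly(q/\eps)))$. They also showed that it can be approached by rounding schemes that use $\poly(q/\eps)$ Gaussian vectors. These bounds are too large to be used, so individual problems have been handled one at a time. Brakensiek, Huang, Potechin and Zwick \cite{BHPZ} separated MAX DI-CUT from MAX CUT, and MAX 2-AND from MAX DI-CUT, by a min-max search over schemes with one Gaussian vector. They conjectured that such schemes are optimal for both problems, as would follow from Austrin's positivity conjecture \cite{A10}. The same authors recently separated MAX SAT from MAX 3-SAT \cite{BHPZ2}.

The introduction of \cite{BHPZ} points to two obstacles to a general method: the doubly exponential running time, and the unbounded number of Gaussian vectors. Is either of them inherent? We show that both are, even for the question of whether a 2-CSP can be approximated as well as MAX CUT.

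\subsection{Our results}

Write $\alpha(\Gamma)$ for the integrality ratio of a finite family $\Gamma$ of nonnegative rational payoffs on two variables.

\begin{theorem}[Main]\label{main}
There is a domain $D$ of size $128$ for which the following promise problem is $\NEXP$-complete under polynomial-time many-one reductions. Given a family $\Gamma$ over $D$, and $1/\eps$ in unary, distinguish
\[\alpha(\Gamma)=\agw\qquad\text{from}\qquad\alpha(\Gamma)\le\agw-\eps .\]
\end{theorem}

\begin{corollary}\label{cor}
Consider algorithms that compute $\alpha(\Gamma)$ to within $\eps$ for families over $D$. We omit factors polynomial in the length of $\Gamma$.
\begin{enumerate}
\item For some $c>0$, no such algorithm runs in time $2^{(1/\eps)^c}$.
\item None runs in time $2^{\poly(1/\eps)}$, unless $\mathsf{EXP}=\NEXP$.
\item None runs in time $2^{2^{(1/\eps)^{o(1)}}}$, unless all of $\NEXP$ can be decided in deterministic time $2^{2^{n^{o(1)}}}$.
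\end{enumerate}
Moreover, unless $\NEXP=\mathsf{coNEXP}$, no sound proof system has proofs of length $2^{\poly(1/\eps)}$ for all true separations $\alpha(\Gamma)\le\agw-\eps$.
\end{corollary}

\begin{theorem}\label{dim}
There is a $c>0$ such that for every small enough $\eps$ some family $\Gamma$ over $D$ has the following two properties. First, $\alpha(\Gamma)=\agw$. Second, every rounding scheme that uses fewer than $(1/\eps)^c$ Gaussian vectors has ratio less than $\agw-\eps$ on some configuration.
\end{theorem}

Thus both bounds of \cite{RS} have the right form. We know of no earlier lower bounds of either kind. The closest work is \cite{RS} itself, and, for promise CSPs, Larrauri's proof that it is undecidable whether certain relaxations solve a given template \cite{L}. Our families use weighted payoffs and depend on $\eps$. We do not settle the conjectures of \cite{A10,BHPZ}, which concern the Boolean domain.

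The difficulty is that an input carries only $\poly(1/\eps)$ useful bits, and the SDP offers only rotation-invariant noise. An exponentially long witness must therefore be stored in the \emph{shape} of the rounding functions. We force these functions to select $n$ orthogonal hyperplanes, to be constant on the resulting orthants, and to encode a probabilistically checkable proof. We then build payoffs for which reaching the ratio $\agw$ requires such functions.

We use the PCP theorem for $\NEXP$ \cite{BFL}, the low-degree test \cite{ALMSS}, and the robust form of Borell's theorem \cite{B,MN,E}. Integrality gaps on Gaussian space go back to Feige and Schechtman \cite{FS}. Testing half-spaces by noise stability is due to Matulef, O'Donnell, Rubinfeld and Servedio \cite{MORS}. The use of a parity that the SDP satisfies but the rounding cannot is modeled on H{\aa}stad's theorem \cite{H}.

\subsection{Organization of paper}

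Section~\ref{pre} sets up the SDP and proves the facts about Gaussian space that we need. Section~\ref{games} shows that a class of games with Gaussian questions is $\NEXP$-hard. Section~\ref{csp} turns these games into 2-CSPs. Section~\ref{upper} proves the matching upper bound, and Section~\ref{concl} lists open problems.

\section{Preliminaries}\label{pre}

\subsection{MAX 2-CSP and the canonical SDP relaxation}

A \emph{payoff} is a function $P:D^2\to\RR_{\ge0}$. An instance of $\Gamma$ is a probability distribution over constraints $(P,x,x')$, where $P\in\Gamma$ and $x\ne x'$ are variables. $\OPT$ is the largest expected payoff of an assignment.

Fix a unit vector $v_0$. A \emph{frame} is a tuple $(v_a)_{a\in D}$ of orthogonal vectors with sum $v_0$. Its \emph{marginal} is the distribution $\pi(a)=\|v_a\|^2$. For $f:D\to\RR$ we write $v_f=\sum_af(a)v_a$.

An SDP solution assigns a frame to each variable, in such a way that $\mu(a,b)=\ip{v_{x,a},v_{x',b}}$ is nonnegative for every constraint. Then $\mu$ is a distribution on $D^2$, called the \emph{configuration} of the constraint. Its \emph{completeness} is $\comp(P,\mu)=\E_\mu P$. $\SDP$ is the largest expected completeness, and $\alpha(\Gamma)=\inf\OPT/\SDP$ over all instances.

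Let $L_\pi$ be the space of mean-zero functions in $L^2(\pi)$. The frames with marginal $\pi$ are exactly the tuples
\begin{equation}\label{frame}
v_a=\pi(a)v_0+J(1_a-\pi(a)),\qquad J:L_\pi\to v_0^\perp\text{ a linear isometry}.
\end{equation}

\subsection{Rounding schemes}

A \emph{rounding scheme of dimension $d$} draws standard Gaussian vectors $r_1,\dots,r_d$ and an independent shared random string $\omega$. A variable with marginal $\pi$ sees the linear map $Z:L_\pi\to\RR^d$ given by $Zf=(\ip{r_i,v_f})_{i\le d}$. It receives a label $F^\omega_\pi(Z)\in D$, which may also depend on private coins. The numbers $\ip{r_i,v_0}$ are independent of $Z$ and may be included in $\omega$. The schemes of \cite{LLZ,BHPZ} have dimension $1$.

For a configuration $\mu$ with marginals $\pi,\pi'$, the maps $Z,Z'$ are jointly Gaussian. Their $d$ coordinates are independent, and $\E(Zf)_i(Z'f')_i=\E_\mu ff'$. The \emph{soundness} of the scheme is
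\[\sound(P,\mu)=\E\,P\big(F^\omega_\pi(Z),F^\omega_{\pi'}(Z')\big),\]
and its ratio on $(P,\mu)$ is soundness divided by completeness. Call $\mu$ \emph{full} if the supports of $\pi$ and $\pi'$ have at least two elements each and $\mu$ is positive on their product. The next lemma is standard (cf.\ \cite{FS,RS}).

\begin{lemma}\label{gap}
Let $(P_e,\mu_e)$ be a finite list with every $P_e\in\Gamma$ and every $\mu_e$ full. For each $\eps>0$ some scheme has $\sound(P_e,\mu_e)\ge\alpha(\Gamma)\comp(P_e,\mu_e)-\eps$ for all $e$.
\end{lemma}

\begin{proof}
Schemes can be mixed, so their soundness vectors form a convex set. If the lemma fails, separation gives a distribution on $e$ under which every scheme has average soundness at most $\alpha(\Gamma)\gamma-\eps$, where $\gamma$ is the average completeness.

Let $d\to\infty$. With probability $1-o(1)$, the map $Z/\sqrt d$ is within $o(1)$ of an isometry, and the inner products between $Z/\sqrt d$ and $Z'/\sqrt d$ are within $o(1)$ of the covariances under $\mu_e$. For each marginal in the list, partition the near-isometries into finitely many cells of diameter $o(1)$. Each cell is a variable, with the frame \eqref{frame} of a nearby isometry. To generate a constraint, sample $e$ and $(Z,Z')$, discard the exceptional outcomes, and apply $P_e$ to the two cells.

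The inner products of the two frames are $\mu_e(a,b)+o(1)$, and they vanish outside the product of the supports. By fullness they are nonnegative and the two cells are distinct. Hence $\SDP\ge\gamma-o(1)$. Every assignment defines a scheme, so $\OPT\le\alpha(\Gamma)\gamma-\eps+o(1)$. This contradicts the definition of $\alpha(\Gamma)$.
\end{proof}

\subsection{Gaussian noise stability}

For $\rho$-correlated standard Gaussian vectors $g,g'\in\RR^d$, let $T_\rho G(g)=\E[G(g')\mid g]$. This operator multiplies the Hermite component of degree $k$ by $\rho^k$. A \emph{half-space} is a function $\sgn\ip{w,\cdot}$ with $\|w\|=1$. Put $\psi(\rho)=\frac2\pi\arcsin\rho$. Two half-spaces satisfy $\ip{H,T_\rho H'}=\psi(\rho\ip{w,w'})$. Recall that
\[\agw=\min_{-1<\rho\le1}\frac{1+\psi(\rho)}{1+\rho},\]
and that the minimum is attained at some $\rho_*\simeq0.689$.

\begin{theorem}[\cite{B,MN,E}]\label{borell}
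For every $\rho\in(0,1)$ there are $C,c>0$, independent of $d$, such that the following holds. If $F:\RR^d\to\{\pm1\}$ has mean zero, then $\delta=\psi(\rho)-\ip{F,T_\rho F}$ is nonnegative, and $\ip{F,H}\ge1-C\delta^c$ for some half-space $H$.
\end{theorem}

The theorem extends to odd $F:\RR^d\to[-1,1]$. Indeed, such an $F$ is a weak limit of odd $\pm1$-valued functions, and both $T_\rho$ and the set of half-spaces are compact.

\begin{lemma}\label{two}
Fix $\rho\in(0,1)$. Let $F,G:\RR^d\to[-1,1]$ have odd parts $F_o,G_o$, and let $H$ be a half-space maximizing $\ip{G,H}$. Then $\delta=\psi(\rho)-\ip{F_o,T_\rho G_o}$ is nonnegative and $\ip{F,H}\ge1-O(\delta^c)$. The constants, including $c>0$, depend only on $\rho$.
\end{lemma}

\begin{proof}
We have $2\ip{F_o,T_\rho G_o}\le\ip{F_o,T_\rho F_o}+\ip{G_o,T_\rho G_o}$, and both terms on the right are at most $\psi(\rho)$. So $\delta\ge0$, and both terms are at least $\psi(\rho)-2\delta$. Therefore $G_o$ is within $O(\delta^{\Omega(1)})$ of $H$ in $L^2$, and $F_o$ is as close to some half-space $H'$. It follows that $\ip{H',T_\rho H}\ge\psi(\rho)-O(\delta^{\Omega(1)})$, so the angle between $H$ and $H'$ is $O(\delta^{\Omega(1)})$. Finally, $\ip{F,H}=\ip{F_o,H}$.
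\end{proof}

The next lemma says that if $f$ changes value only across certain coordinate hyperplanes, then $f$ is nearly constant on their orthants.

\begin{lemma}\label{orthant}
Let $S\subseteq[d]$ with $|S|\le m$. Let $g,g'$ be $\rho$-correlated with $0<\rho<1$. Put $p=\arccos(\rho)/\pi$ and $K=\{i\in S:g_ig_i'<0\}$. For $f:\RR^d\to\{\pm1\}$ let $\beta=\Pr[f(g)\ne f(g'),\ K=\emptyset]$. Then some function $\tilde f$ of $(\sgn g_i)_{i\in S}$ satisfies
\[\Pr[f\ne\tilde f]\le\frac{2m^2\beta+m^3p^3}{1-\rho}.\]
\end{lemma}

\begin{proof}
Let $g''$ be $g'$ with the coordinates in $K$ negated. Since $\rho>0$, the joint density at $(g,g')$ is at most the joint density at $(g,g'')$. Hence $\Pr[f(g)\ne f(g''),\ K=I]\le\beta$ for every $I\subseteq S$. At most $2m^2$ sets $I$ have $|I|\le2$, and $\Pr[|K|\ge3]\le m^3p^3$. So $\Pr[f(g)\ne f(g'')]\le2m^2\beta+m^3p^3$.

Condition on the signs $s=(\sgn g_i)_{i\in S}$. Let $f_s$ be the function that replaces $g_i$ by $s_i|g_i|$ for $i\in S$ and then applies $f$. By symmetry, $(f(g),f(g''))$ is now distributed as $(f_s(g),f_s(g'))$ for an unconditioned pair. If $f_s$ takes its minority value with probability $a$, these two values differ with probability at least $\frac12(1-\rho)\operatorname{Var}f_s\ge(1-\rho)a$. Let $\tilde f(s)$ be the majority value of $f_s$, and average over $s$.
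\end{proof}

\section{Games with Gaussian questions}\label{games}

\subsection{Cube systems}

A \emph{cube system} on $n$ coordinates consists of sets $S_1,S_2,\ldots\subseteq[n]$ and a Boolean circuit of fan-in two. The unknowns are Boolean \emph{tables} $f_a$ on the $n$-dimensional cube, where $f_a$ may depend only on the coordinates in $S_a$. At a point $w$ the circuit reads $w,f_1(w),f_2(w),\ldots$ and accepts or rejects. Its inputs and gates are called \emph{wires}.

The system is \emph{satisfiable} if there is a random choice of tables for which the circuit always accepts and each $f_a$, taken alone, is a uniformly random function of its coordinates. The following is a gap version of the dependency-quantified formula problem of Peterson and Reif \cite{PR}. Its proof uses only standard techniques.

\begin{proposition}\label{cube}
For every language in $\NEXP$ there is a polynomial-time map from inputs to pairs consisting of an integer $m\ge4$, in unary, and a cube system with at most $m$ wires. For a yes-input the system is satisfiable. For a no-input, every choice of tables is rejected on at least a $1/m$ fraction of the points.
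\end{proposition}

\begin{proof}
By \cite{BFL}, the language has a nonadaptive polynomial-time verifier with perfect completeness and soundness $\frac12$. It draws $r\in\{0,1\}^k$ and reads a proof $\{0,1\}^k\to\{0,1\}$ at positions $a_1(r),\dots,a_Q(r)$, where $k$ and $Q$ are polynomial.

\emph{Uniform queries.} We use the low-degree test of \cite{ALMSS}. There are constants $C_0\ge3$ and $\delta_0>0$ such that the following holds whenever $|\FF|\ge C_0k^3$. Suppose that for all but a $\delta\le\delta_0$ fraction of pairs $(z,y)$, the restriction $\lambda\mapsto A(z+\lambda y)$ of $A:\FF^k\to\FF$ has degree at most $k$. Then $A$ is $2\delta$-close to a polynomial $\tilde A$ of total degree at most $k$.

Take such a field, of characteristic $2$ and polynomial size. A new verifier draws $w=(r,z,y)$ and reads $A$ at the points $z+\lambda y$ for $\lambda\in\FF$, and $a_i(r)+\lambda y$ for $\lambda\ne0$. It checks that on each of these lines the values fit a polynomial of degree at most $k$. It also checks that the values extrapolated to the $a_i(r)$ are bits that the old verifier accepts. The multilinear extension of a correct proof always passes.

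Suppose that $A$ is rejected with probability $\delta\le\delta_0$. Each query is uniformly distributed, so all answers agree with $\tilde A$ except with probability $2\delta(Q+1)|\FF|$. In that case the extrapolated values are the $\tilde A(a_i(r))$. Soundness of the old verifier now gives $\delta\ge1/\poly$ on no-inputs.

\emph{Routing.} View $w$ as a bit string, and $A$ as a tuple of tables that depend only on the last block $y$. A \emph{controlled flip} is a bijection $\tau(w)=w\oplus c(w)e_i$, where $c$ is a polynomial-size circuit that does not read $w_i$. Every invertible $\FF_2$-linear map is a product of polynomially many controlled flips, by Gaussian elimination. Hence each answer has the form $A\circ\tau_1\circ\dots\circ\tau_T(w)$ with $T$ polynomial.

For each query put $A_0=A$. For $j\le T$, with $\tau_j(w)=w\oplus c(w)e_i$, introduce unrestricted tables $A_j$ and tables $B_j^0,B_j^1$ that may not depend on $w_i$. The circuit checks that
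\[A_{j-1}(w)=B_j^{w_i}(w),\qquad A_j(w)=B_j^{w_i\oplus c(w)}(w),\]
and runs the new verifier with $A_T(w)$ as the answer. Honest tables pass. Conversely, if the checks hold at both $w$ and $\tau_j(w)$, then $A_j(w)=A_{j-1}(\tau_j(w))$. Since the $\tau_j$ are bijections, a rejection probability of $\delta$ implies that $A_T$ is the true answer except with probability $2T\delta$. So $\delta\ge1/\poly$ on no-inputs.

\emph{Masking.} Replace each table by the XOR of two tables with the same set of allowed coordinates. In the honest solution, choose one of the two uniformly at random.
\end{proof}

\subsection{The game}

Let $\Sigma=\{\pm1\}^3$, and let $M\ge10$ be an integer. An \emph{$M$-game} has $N\le M$ \emph{types} and at most $M$ \emph{tests} $(t,t',\rho,\varphi,s)$. Here $t,t'\in[N]$ and $\varphi:\Sigma^2\to\{-1,0,1\}$. The numbers $\rho$ and $s$ are rational, with $\frac45\le|\rho|\le1-\frac1M$ and $|s|\le1$.

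A \emph{strategy of dimension $d$} consists of left maps $A_t:\RR^d\to\Sigma$ and right maps $B_t:\RR^d\to\Sigma$. They may use a shared random string $\omega$ and private coins. The strategy is \emph{symmetric} if $A_t=B_t$ for all $t$. Its \emph{margin} is the minimum, over all tests, of
\[\E\,\varphi(A_t(g),B_{t'}(g'))-s,\qquad g,g'\ \rho\text{-correlated}.\]

\begin{proposition}\label{game}
From a cube system with $n$ coordinates and at most $m$ wires, $m\ge4$, one can compute in time $\poly(m)$ an $M$-game with $M=\poly(m)$ such that:
\begin{enumerate}
\item[(a)] if the system is satisfiable, then some symmetric strategy has margin at least $1/M$;
\item[(b)] if a strategy of dimension $d$ has margin greater than $-1/M$, then $d\ge n$, and some choice of tables is rejected on less than a $1/m$ fraction of the points.
\end{enumerate}
\end{proposition}

The types are the ordered triples of wires, and an answer gives a value to each wire of the triple. In the \emph{honest} strategy, the shared randomness selects a solution of the system, and both sides evaluate the wires at $w=(\sgn g_i)_{i\le n}$. We write $X_i$ for the wire of coordinate $i$. We say that a wire \emph{flips} if its left and right values differ.

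Let $\eta=m^{-C_1}$ for a large constant $C_1$. Put $\rho_1=1-\eta^2/m^2$, $\rho_2=1-m^{-16}$ and $p=\arccos(\rho_2)/\pi$. Since $1-\cos\pi p\ge2p^2$, we have $p\le m^{-8}$. Each test below comes with a \emph{target} that the honest strategy attains. In tests 2--5 both sides use the same triple, which contains the wires mentioned.
\begin{enumerate}
\item \emph{Consistency.} For any two occurrences of a wire in triples, one on the left and one on the right, $\varphi$ is the product of the two values and $\rho=\rho_1$. The target is $1-2\eta$. It is attained because some sign changes with probability at most $\eta$.
\item \emph{Half-spaces.} For each $i$, let $\varphi=-X_iX_i'$ and $\rho=-\frac45$. The target is $\psi(\frac45)$.
\item \emph{Orthogonality.} For $i\ne j$, let $\varphi=-X_iX_i'X_jX_j'$ and $\rho=\frac45$. The target is $-\psi(\frac45)^2$.
\item \emph{Dependence.} For each table $f_a$ and each $I\subseteq S_a$ with $|I|\le2$, let $\rho=\rho_2$. Let $\varphi$ be $(-1)^{|I|+1}$ times the indicator that $f_a$ and all $X_i$, $i\in I$, flip. The target is the honest value.
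\item \emph{Gates.} For each gate, $\varphi$ indicates that the left answer obeys the gate. One more test indicates that the left value of the output wire is ``accept''. Here $\rho=\frac45$ and the target is $1$.
\end{enumerate}
The targets in test 4 do not depend on the solution. An honest table is a uniformly random function, so it flips with probability exactly $\frac12$ whenever some coordinate in $S_a$ flips. The honest probabilities are thus $\frac12(1-(1-p)^{|S_a|})$ for $I=\emptyset$, and $\frac12p^{|I|}$ otherwise.

For each test let $s$ be a rational number that lies between $\eta$ and $2\eta$ below the target. Take $M=\poly(m)$ large enough that $M\ge m^2/\eta^2$ and that $M$ bounds the numbers of types and tests. Then (a) holds.

\subsection{Analysis of the game}

\begin{proof}[Proof of Proposition~\ref{game}(b)]
Every test has value at least its target minus $3\eta$. Call a nonnegative function of $\omega$ \emph{small} if its expectation is $O(m^C\eta^c)$, for absolute constants $C,c>0$ that do not depend on $C_1$. A sum of $\poly(m)$ small quantities is small. By Jensen's inequality, so is a fixed root of a small quantity. Unless stated otherwise, probabilities below are conditioned on $\omega$.

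\emph{Step 1: each wire is a single function.} Take a left and a right occurrence of a wire. Let $F,G:\RR^d\to[-1,1]$ be their values, averaged over private coins. By test 1, $\delta=1-\ip{F,T_{\rho_1}G}$ is small. We have $\|T_{\rho_1}G\|\ge1-\delta$, and so
\[\|F-T_{\rho_1}G\|^2\le2\delta,\qquad\|G-T_{\rho_1}G\|^2\le\|G\|^2-\|T_{\rho_1}G\|^2\le2\delta.\]
Thus all occurrences of the wire are at small $L^2$ distance from one function $G$, for which $1-\|G\|$ is small. Each occurrence therefore equals $\sgn G$ except with small probability. From now on we identify the wire with $\sgn G$. This changes the value of each test by a small quantity.

\emph{Step 2: the coordinates are half-spaces.} Let $X_o$ and $X_e$ be the odd and even parts of $X_i$. The value of test 2 is $\ip{X_o,T_{4/5}X_o}-\ip{X_e,T_{4/5}X_e}$, and the subtracted term is nonnegative. By Theorem~\ref{borell}, $X_i$ equals a half-space $\sgn\ip{w_i,\cdot}$ except with small probability.

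\emph{Step 3: they are orthogonal.} Let $h_i=\sgn\ip{w_i,g}\sgn\ip{w_i,g'}$, where $g,g'$ are $\frac45$-correlated. In terms of the independent standard normals $u_i,u_i'$ proportional to $\ip{w_i,g+g'}$ and $\ip{w_i,g-g'}$, we have $h_i=h(u_i,u_i')$ with $h(u,u')=\sgn(9u^2-u'^2)$. The pairs $(u_i,u_i')$ and $(u_j,u_j')$ are $\ip{w_i,w_j}$-correlated.

The function $h$ is even, so only even Hermite degrees occur in it. Its component $h^{=2}$ of degree $2$ is nonzero, because $h$ is nonconstant and increasing in $u^2$. Hence
\[\E\,h_ih_j\ge\psi(\tfrac45)^2+\|h^{=2}\|^2\ip{w_i,w_j}^2.\]
By test 3, $\theta=\max_{i\ne j}|\ip{w_i,w_j}|$ is small.

Call $\omega$ \emph{bad} if $n\theta>\frac12$. The indicator of this event is small. If $\omega$ is not bad, the $w_i$ are linearly independent, so $d\ge n$. Multiplying them by the inverse square root of their Gram matrix makes them orthonormal and moves each by $O(n\theta)$. After a rotation, we may therefore assume that $X_i=\sgn g_i$ except with small probability. For bad $\omega$ we count every error probability below as $1$.

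\emph{Step 4: the tables depend only on the permitted signs.} Let $K$ be the set of coordinates in $S_a$ whose sign changes under noise $\rho_2$. Since $1[K=\emptyset]\le1-|K|+\binom{|K|}2$,
\[\beta_a:=\Pr[f_a\text{ flips},\ K=\emptyset]\le\sum_{I\subseteq S_a,\,|I|\le2}(-1)^{|I|}\Pr[f_a\text{ flips},\ I\subseteq K].\]
For the honest strategy, the right side has expectation
\[\tfrac12\,\E\Big[1[K\ne\emptyset]\tbinom{|K|-1}2\Big]\le\E\tbinom{|K|}3\le m^3p^3.\]
Test 4 bounds each signed term by its honest value, up to a small error. So $\E_\omega\beta_a\le m^3p^3+O(m^C\eta^c)$. Lemma~\ref{orthant} now gives a function $\tilde f_a$ of the signs in $S_a$ with
\[\E_\omega\Pr[f_a\ne\tilde f_a]\le m^{16}\cdot3m^5p^3+O(m^C\eta^c)\le3m^{-3}+O(m^C\eta^c).\]

\emph{Step 5: the circuit accepts.} By test 5, all gates are obeyed and the output is ``accept'', except with small probability. So the tables $\tilde f_a$ are rejected with probability at most $3m^{-2}+O(m^C\eta^c)$, on average over $\omega$. This is less than $1/m$ when $C_1$ is large. Some $\omega$ does at least as well as the average, and such an $\omega$ is not bad.
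\end{proof}

\section{From games to 2-CSPs}\label{csp}

Let $D=\{\pm1\}^4\times\Sigma$. We write a label as $(y_1,y_2,y_3,y_4,\sigma)$, and use primes for the second variable of a constraint.

\begin{proposition}\label{red}
From an $M$-game one can compute in polynomial time a family $\Gamma$ over $D$ and a number $\eps=M^{-C_2}$, for an absolute constant $C_2$, such that $\alpha(\Gamma)\le\agw$ and:
\begin{enumerate}
\item[(a)] if some symmetric strategy has margin at least $1/M$, then $\alpha(\Gamma)=\agw$;
\item[(b)] there is a finite list of payoffs in $\Gamma$ and full configurations with the following property. If a scheme of dimension $d$ has $\sound\ge(\agw-\eps)\comp-\eps$ on the whole list, then the game has a strategy of dimension $d$ with margin greater than $-1/M$.
\end{enumerate}
\end{proposition}

\subsection{Intuition for the construction}

We include cut constraints on the bits $y_j$. To reach the ratio $\agw$, a scheme must then round these bits by a hyperplane. This has two consequences.

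First, the product $y_1y_3y_4$ is rounded to an unbiased bit, although the SDP can keep it equal to $1$. This allows us to prescribe one payoff for the SDP and a different one for the rounding.

Second, a correlation $b$ is rounded to $\psi(b)$. If the SDP is paid according to the tangent of $\psi$ at $u$, then the rounding has spare value unless $b$ is close to $u$. In this way we can prescribe which configurations are the hard ones. The correlation between $y_1$ and $y_2$ will name a type, and on the hard configurations the scheme must use $\sigma$ to play the game.

\subsection{The payoffs}

Put
\[\Delta=\frac1{20M^2},\qquad\kappa=\frac1{300M},\qquad\kappa'=\frac{\kappa\Delta^2}4,\qquad b_t=\frac45+\frac t{10N}\quad(t\in[N]).\]
For $u\in[\frac45,1-\frac1M]$ let $\ell_u(b)=\psi(u)+\psi'(u)(b-u)$. Since $\psi'(u)\le\sqrt M$, we have $|\ell_u|\le3M$ on $[-1,1]$.

\begin{lemma}\label{tangent}
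For $b\in[-1,1]$ we have $\psi(b)\ge\ell_u(b)$. If $|b-u|\ge\Delta$, then $\psi(b)\ge\ell_u(b)+\Delta^2/2$.
\end{lemma}

\begin{proof}
On $[0,1]$ this holds because $\psi$ is convex there and $\psi''\ge1$ on $[0.7,1)$. On $[-1,0]$ the difference $\psi-\ell_u$ is concave, so it suffices to check $b=-1$ and $b=0$. At both points the difference increases with $u$, and for $u=\frac45$ it exceeds $\frac14$.
\end{proof}

The family $\Gamma$ contains the eight \emph{cut payoffs}
\[Q_{j,\theta}=\tfrac12(1+\theta y_jy_1'),\qquad j\in[4],\ \theta=\pm1.\]
It also contains one payoff for each test $(t,t',\rho,\varphi,s)$. To define it, put
\[(c_1,c_2,c_3)=(y_1y_2,\ y_1'y_2',\ \sgn(\rho)\,y_1y_1'),\qquad(u_1,u_2,u_3)=(b_t,\ b_{t'},\ |\rho|),\]
and
\[R=1+\kappa\sum_ic_i+\kappa'\big(\varphi(\sigma,\sigma')-s\big),\qquad U^*=\frac1{\agw}\Big(1+\kappa\sum_i\ell_{u_i}(c_i)\Big).\]
Let $U$ be a rational-valued function of $(c_1,c_2,c_3)$ with $U^*-\eps\le U\le U^*$. The \emph{test payoff} is
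\[P=R+y_1y_3y_4\,(U-R).\]
We have $0.98\le R\le1.02$ and $1.1\le U\le1.2$. As $P$ equals either $U$ or $2R-U$, it follows that $0\le P\le U$.

\subsection{The rounding algorithm}

\begin{proof}[Proof of Proposition~\ref{red}(a)]
We show that $\alpha(\Gamma)\ge\agw$. The reverse inequality is proved in Section~\ref{hard}.

Let $(A_t)$ be the symmetric strategy, of dimension $d$, and take any SDP solution. Draw a Gaussian vector $r$ and an independent Gaussian matrix $G$ with $d$ rows. For each variable, choose the type $t$ for which $b_t$ is closest to $\ip{v_{y_1},v_{y_2}}$, and set
\[y_j=\sgn\ip{r,v_{y_j}},\qquad\sigma=A_t(Gv_{y_1}).\]
This achieves the ratio $\agw$ on the cut payoffs, by the definition of $\agw$.

Consider a test payoff with configuration $\mu$, and let $\bar c_i=\E_\mu c_i$. Negating $r$ negates $y_1y_3y_4$ and leaves $U-R$ unchanged. So the expected payoff of the rounded solution is
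\[\E R=1+\kappa\sum_i\psi(\bar c_i)+\kappa'(\E\varphi-s).\]
On the other hand $\E_\mu P\le\E_\mu U^*$, and each $\ell_u$ is affine. Therefore
\begin{equation}\label{slack}
\E R-\agw\E_\mu P\ge\kappa\sum_i\big(\psi(\bar c_i)-\ell_{u_i}(\bar c_i)\big)+\kappa'(\E\varphi-s).
\end{equation}
If $|\bar c_i-u_i|\ge\Delta$ for some $i$, then by Lemma~\ref{tangent} the first term is at least $2\kappa'$. The second term is at least $-2\kappa'$.

Otherwise the two variables receive the types $t$ and $t'$, because $\Delta\le1/(20N)$. The vectors to which they apply the strategy are $\tilde\rho$-correlated, with $|\tilde\rho-\rho|<\Delta$. For fixed $\omega$,
\[\E\varphi=\sum_{a,b\in\Sigma}\varphi(a,b)\ip{\Pr[A_t=a],\,T_{\tilde\rho}\Pr[A_{t'}=b]}.\]
The derivative of this expression in $\tilde\rho$ has absolute value at most $8\max_kk|\tilde\rho|^{k-1}\le8/(1-|\tilde\rho|)\le16M$. So $\E\varphi$ differs from the value of the test by at most $16M\Delta<1/M$, and $\E\varphi\ge s$.

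In both cases the right side of \eqref{slack} is nonnegative. Hence $\OPT\ge\agw\,\SDP$.
\end{proof}

\subsection{The hard configurations}\label{hard}

Let $\pi_t$ be the following distribution on $D$. The bits $y_1$, $y_3$ and $y_1y_2$ are independent, with means $0$, $0$ and $b_t$. The fourth bit is $y_4=y_1y_3$, and $\sigma$ is a fixed constant. All four bits $y_j$ are unbiased, and $y_3$ is uncorrelated with the other three.

For $|\rho|<1$, define a configuration $\mu(t,j,t',\rho)$ as follows. Draw unbiased bits $y_j$ and $y_1'$ with correlation $\rho$. Then complete the two labels independently, according to $\pi_t$ and $\pi_{t'}$ conditioned on these bits. This configuration is full. For $f,f'$ of mean zero, $\E ff'=\rho\ip{f,y_j}\ip{f',y_1}$. Consequently $Zy_j$ and $Z'y_1$ are $\rho$-correlated, and the restrictions of $Z$ and $Z'$ to the orthogonal complements of these functions are independent of everything else.

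The list in Proposition~\ref{red}(b) consists of:
\begin{itemize}
\item the cut payoff $Q_{j,\theta}$ with $\mu(t,j,1,\theta\rho_*)$, for all $t$, $j$ and $\theta$;
\item the payoff of each test $(t,t',\rho,\varphi,s)$ with $\mu(t,1,t',\rho)$.
\end{itemize}

\begin{proof}[Proof of Proposition~\ref{red}(b), and of $\alpha(\Gamma)\le\agw$]
Take any scheme. For fixed $\omega$, let $Y_{t,j}(Z)$ be the bit $y_j$ of the label $F^\omega_{\pi_t}(Z)$, and let $\bar Y_{t,j}(g)=\E[Y_{t,j}\mid Zy_j=g]$.

The two cut configurations for $(t,j)$ have completeness $\frac12(1+\rho_*)$. Averaging their soundness over $\theta$ cancels the even Hermite degrees and leaves
\[\tfrac12+\tfrac12\E_\omega\ip{(\bar Y_{t,j})_o,\,T_{\rho_*}(\bar Y_{1,1})_o}.\]
By Lemma~\ref{two} this is at most $\frac12(1+\psi(\rho_*))=\agw\cdot\frac12(1+\rho_*)$. Lemma~\ref{gap} then gives $\alpha(\Gamma)\le\agw$.

Now let the scheme be as in (b). All payoffs are at most $2$, so $\sound\ge\agw\comp-3\eps$ on the list. The deficit $\delta$ in Lemma~\ref{two}, for $F=\bar Y_{t,j}$ and $G=\bar Y_{1,1}$, thus has expectation at most $6\eps$. Let $H=H^\omega$ be a half-space best correlated with $\bar Y_{1,1}$. By Lemma~\ref{two} and Jensen's inequality, for all $t$ and $j$,
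\begin{equation}\label{rigid}
\Pr[Y_{t,j}(Z)\ne H(Zy_j)]=O(\eps^c),
\end{equation}
with absolute constants.

Put $\xi(Z)=H(Zy_1)H(Zy_3)H(Zy_4)$. We define a strategy with the same shared string $\omega$, using private coins for the sampling.
\begin{itemize}
\item $A_t(g)$ is the component $\sigma$ of $F^\omega_{\pi_t}(Z)$, where $Z$ is sampled conditioned on $Zy_1=g$ and $\xi(Z)=-1$.
\item $B_t(g)$ is the same component, where $Z$ is sampled conditioned only on $Zy_1=g$.
\end{itemize}

Fix a test, and let $V$ be the value of this strategy on it. In the soundness of the test payoff, replace the eight bits $y_j,y_j'$ by $H(Zy_j),H(Z'y_j)$. By \eqref{rigid}, this changes the soundness by $O(\eps^c)$. After the replacement $c_i$ has mean $\psi(u_i)$, and
\[P=\Big(1+\kappa\sum_ic_i\Big)+\xi\cdot\Big(U-1-\kappa\sum_ic_i\Big)+\kappa'(1-\xi)(\varphi-s).\]
The vector $Zy_3$ is independent of $(Zy_1,Zy_2,Zy_4,Z')$. So $\xi$ is an unbiased bit independent of this tuple, and the middle term has mean zero.

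The last term has mean $\kappa'\,\E[\varphi-s\mid\xi=-1]$. Given $\omega$ and $\xi=-1$, the vectors $Zy_1$ and $Z'y_1$ are still $\rho$-correlated, and the two labels are independent given these vectors. So this mean is $\kappa'(V-s)$, and
\[\sound=1+\kappa\sum_i\psi(u_i)+\kappa'(V-s)\pm O(\eps^c).\]

Under $\mu(t,1,t',\rho)$ we have $y_1y_3y_4=1$, so $P=U$. Also $\E c_i=u_i$. Hence
\[\agw\comp\ge1+\kappa\sum_i\psi(u_i)-\eps.\]
Comparing the two displays gives $\kappa'(V-s)\ge-O(\eps^c)$. Since $\kappa'=\Theta(M^{-5})$, we get $V-s>-1/M$ when $C_2$ is large.
\end{proof}

\subsection{Proofs of the lower bounds}

\begin{proof}[Proof of hardness in Theorem~\ref{main}]
Compose Propositions~\ref{cube}, \ref{game} and~\ref{red}. The number $1/\eps$ is polynomial in the input length. A yes-input gives $\alpha(\Gamma)=\agw$. Suppose that $\alpha(\Gamma)>\agw-\eps$. Lemma~\ref{gap} provides a scheme as in Proposition~\ref{red}(b), and hence a strategy with margin greater than $-1/M$. By Proposition~\ref{game}(b), some choice of tables is rejected on less than a $1/m$ fraction of the points. So the input is a yes-input.
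\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Computing $\alpha(\Gamma)$ to within $\eps/3$ solves the problem of Theorem~\ref{main}, and the reduction has $1/\eps=\poly(n)$. This gives items 2 and 3. Guessing a proof of the separation gives the last statement. For item 1, apply the reduction to a language in $\mathsf{EXP}$ that cannot be decided in time $2^n$. Such a language exists by the time hierarchy theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{dim}]
Take the cube system on $n$ coordinates that has no tables and always accepts. The resulting family has $\alpha(\Gamma)=\agw$, and its parameter $\eps_n$ is at least $n^{-C}$ for an absolute constant $C$. By Propositions~\ref{red}(b) and~\ref{game}(b), a scheme with ratio at least $\agw-\eps_n$ on all configurations has dimension at least $n$. Choose $n=\lfloor(1/\eps)^{1/C}\rfloor$.
\end{proof}

\section{A matching upper bound}\label{upper}

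To complete the proof of Theorem~\ref{main}, we read the argument of Raghavendra and Steurer \cite{RS} as a nondeterministic algorithm.

\begin{proposition}
Let $\Gamma$ be a family over a domain of size $q$, and let $r\le1$ and $\eps>0$ be rational. Then $\alpha(\Gamma)\ge r$ can be distinguished from $\alpha(\Gamma)\le r-\eps$ in nondeterministic time $2^{\poly(q/\eps)}\poly(|\Gamma|)$.
\end{proposition}

\begin{proof}
Discard zero payoffs and scale the others to have maximum $1$. This does not change $\alpha(\Gamma)$, and a random assignment shows that now $\SDP\ge q^{-2}$ for every instance. Put $\delta=\eps/(4q^2)$, $\eta=\delta/(16q^2)$ and $d=\poly(q/\eta)$. Let $\mathcal N$ be an $(\eta/10)$-net of the frames in $\RR^{d+1}$, of size $2^{\poly(q/\eps)}$.

Call a pair $(v,v')\in\mathcal N^2$ \emph{admissible} if $\ip{v_a,v_b'}\ge-\eta$ for all $a,b$. A \emph{certificate} is a random map $\chi$ from $\mathcal N$ to distributions on $D$ such that, for every $P\in\Gamma$ and every admissible pair,
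\[\E\,P(\chi(v),\chi(v'))\ge r\sum_{a,b}P(a,b)\ip{v_a,v_b'}-\delta.\]
Here the two labels are drawn independently given $\chi$. By Carath\'eodory's theorem, the support of $\chi$ need exceed the number of inequalities by at most one. The estimates below leave room for constant-factor changes in $\eta$ and $\delta$, so $\poly(q/\eps)$ bits of precision suffice. Thus a certificate can be guessed and checked in the stated time.

Suppose that a certificate exists, and take any SDP solution. Compose the isometries in \eqref{frame} with a random Gaussian projection to $\RR^d$. Move each result to a nearest isometry, and move the resulting frame to a nearest point of $\mathcal N$. By Chebyshev's inequality, the inner products of a given constraint change by at most $\eta$, except with probability $\eta$. Rounding with $\chi$ then gives value at least $r\,\SDP-2\delta$. Hence $\alpha(\Gamma)\ge r-\eps/2$.

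Suppose that no certificate exists, even with $\delta/2$ in place of $\delta$. By separation, there is a distribution over payoffs and admissible pairs on which every $\chi$ has value at most $r\gamma-\delta/2$. Here $\gamma$ is the average of $\sum_{a,b}P(a,b)\ip{v_a,v_b'}$. Form an instance with $L$ copies of each point of $\mathcal N$, applying each constraint to random distinct copies. An assignment defines a map $\chi$, so $\OPT\le r\gamma-\delta/2+O(1/L)$.

Let $\lambda=q^2\eta$. Give each variable the frame $\sqrt{1-\lambda}\,v\oplus\sqrt\lambda\,u$, where the frames $u$ are those of independent uniformly random labels. The inner products become $(1-\lambda)\ip{v_a,v'_b}+\lambda/q^2\ge0$. So this is an SDP solution, and its value is at least $\gamma-2\lambda=\gamma-\delta/8$. For large $L$ we obtain $\OPT<r\,\SDP$, that is, $\alpha(\Gamma)<r$.
\end{proof}

Applying the proposition with a rational $r\in[\agw-\eps/2,\agw]$ and accuracy $\eps/2$ places the problem of Theorem~\ref{main} in $\NEXP$.

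\section{Conclusion}\label{concl}

We have determined the complexity of approximating the integrality ratio of a 2-CSP. We have also shown that the number of Gaussian vectors in near-optimal rounding schemes must in general grow polynomially in $1/\eps$. Any method that is substantially better than that of \cite{RS} must therefore use special features of the problem at hand. Two questions remain.

\textbf{Smaller domains.} We have not tried to minimize the number $128$. What is the smallest domain for which Theorems~\ref{main} and~\ref{dim} hold? Austrin's positivity conjecture suggests that the Boolean domain behaves differently. Theorem~\ref{dim} shows that a proof that one Gaussian vector suffices there cannot extend to all domains.

\textbf{A single problem.} Our families depend on $\eps$. Is there one finite family over a fixed domain whose ratio is hard to compute as $\eps\to0$? Is there a natural problem whose optimal rounding needs infinitely many Gaussian vectors?

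\end{document}
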